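\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Tt}{\mathcal T}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\numberwithin{equation}{section}

\title{Existence of the Mixing-Time Exponent for Ferromagnetic\\
Glauber Dynamics on Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

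\begin{document}
\maketitle

\begin{abstract}
We study Glauber dynamics for the ferromagnetic Ising model on sparse random graphs with $n$ vertices. We prove that $n^{-1}\log\tmix$ converges to a constant, at every temperature and for arbitrary external fields with a limiting distribution. The result covers the configuration model with finite mean degree, random regular graphs, Erd\H{o}s--R\'enyi graphs and the random-field model on each of them. We also prove that the energy barrier between the two constant configurations, divided by $n$, has a limit, as conjectured by Dommers, den Hollander, Jovanovski and Nardi. The proofs replace exponentially long excursions by random increasing paths and transfer these paths between graphs of different sizes. The main technical steps are a rewiring scheme that preserves several entropies simultaneously, and a proof that the state reached from the all-minus configuration is essentially a local function of the graph and of independent noise, even after an exponentially long time.
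\end{abstract}

\section{Introduction}

At low temperature, the Glauber dynamics of a ferromagnet on a sparse random graph can need a time exponential in the number of vertices to reach equilibrium. On the complete graph, the exponent is a barrier of an explicit free energy in one variable. On a sparse graph, the cost of a transition depends on the geometry of large cuts, and the chain can be held up by rare dense subgraphs. It is then unclear whether the exponent settles down at all as the graph grows. We prove that it does.

\subsection{The model and its time scales}

Let $G$ be a multigraph on $[n]$, let $\beta>0$ and let $h\in\mathbb R^n$. For $\sigma\in\{\pm1\}^n$, set
\[
 \Hh(\sigma)=-\beta\sum_{uv\in E(G)}\sigma_u\sigma_v-\sum_vh_v\sigma_v,
 \qquad \mu(\sigma)=Z^{-1}e^{-\Hh(\sigma)}.
\]
In the Glauber dynamics, each spin is resampled at rate one from its conditional law under $\mu$. The Dirichlet form is
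\[
 \Ee(f)=\sum_{\{\sigma,\sigma'\}}\mathsf c(\sigma,\sigma')\bigl(f(\sigma)-f(\sigma')\bigr)^2,
 \qquad
 \mathsf c(\sigma,\sigma')=\frac{\mu(\sigma)\mu(\sigma')}{\mu(\sigma)+\mu(\sigma')},
\]
where the sum runs over pairs at Hamming distance $d(\sigma,\sigma')=1$. Write $\trel$ for the inverse spectral gap and $\tmix$ for the worst-case total variation mixing time at level $1/4$. The \emph{communication height} and \emph{energy barrier} are
\[
 \Phi=\min_{\Gamma}\max_{\sigma\in\Gamma}\Hh(\sigma),
 \qquad \Gamma^\star=\Phi-\Hh(-\one),
\]
where $\Gamma$ ranges over single-flip paths from $-\one$ to $\one$.

We take $G=G_n$ to be the configuration model with degrees $(d_v)_{v\le n}$, obtained by matching half-edges uniformly. Degrees and fields may depend on $n$. Our only assumption is that
\begin{equation}\label{eq:ass}
 \frac1n\sum_v\delta_{(d_v,h_v)}\longrightarrow\mathfrak p
 \quad\text{weakly and with finite first absolute moments.}
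\end{equation}
That is, the convergence holds in the Wasserstein-1 distance. The fields need not have a common sign.

\subsection{Related work and comparison}

\paragraph{Mixing at fixed temperature.}
Mossel and Sly~\cite{MS} locate the threshold between fast and exponentially slow mixing on random regular and Erd\H{o}s--R\'enyi graphs. Can, van der Hofstad and Kumagai~\cite{CHK} find the exact exponent for the \emph{annealed} model on regular graphs. It stays bounded as $\beta\to\infty$, whereas their lower bound for the quenched model grows linearly in $\beta$. First-moment calculations therefore miss the quenched exponent at low temperature. They obtain the quenched free energy at fixed magnetization along subsequences only. Gheissari, Perkins and Yap~\cite{GPY} determine this free energy up to the reconstruction threshold. Sharp transition times are known on dense random graphs~\cite{BMP}, and barriers on sparse graphs have been studied numerically~\cite{CRZ}.

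\paragraph{The zero-temperature barrier.}
Dommers~\cite{Dom} and Dommers, den Hollander, Jovanovski and Nardi~\cite{DHJN} bound $\Gamma^\star/n$ between two constants. The existence of a limit for the configuration model is conjectured in \cite[Section~1.6]{DHJN}. The same question for sparse Erd\H{o}s--R\'enyi graphs is left open in \cite[Section~1.3.4]{DHJN}.

\paragraph{Comparing different sizes.}
The interpolation method~\cite{GT,BGT} proves the existence of limits by splitting a system into blocks. It needs a sign condition, which ferromagnetic interactions do not satisfy. For Gaussian spin glasses, Ho~\cite{Ho} recently removed this condition by using the symmetry between blocks to show that their overlaps agree. We also use this symmetry, through an entropy argument.

\paragraph{Comparison with our work.}
To our knowledge, the literature contains no proof that the quenched exponent exists at all temperatures, even for regular graphs in zero field. Convergence of free energies would not suffice, for two reasons. First, a transition uses exponentially many paths, and its rate depends on the entropy of every cross-section of this family. Second, the mixing time is determined by the deepest of all traps, which is not identified in advance.

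\section{Main Results}

\subsection{The mixing-time exponent and the energy barrier}

\begin{theorem}[Existence of the exponent]\label{thm:main}
Assume \eqref{eq:ass}. For every $\beta>0$ there is a constant $\gamma=\gamma(\beta,\mathfrak p)\in[0,\infty)$ such that, for every $\varepsilon>0$, some $c>0$ and all large $n$,
\[
 \Pp\Bigl(\Bigl|\frac1n\log\tmix-\gamma\Bigr|>\varepsilon\Bigr)
 +\Pp\Bigl(\Bigl|\frac1n\log\trel-\gamma\Bigr|>\varepsilon\Bigr)\le e^{-cn}.
\]
\end{theorem}

The second result gives the limit conjectured in \cite{DHJN}.

\begin{theorem}[Existence of the limiting barrier]\label{thm:barrier}
Assume \eqref{eq:ass}. There is a constant $\gamma^\star=\gamma^\star(\beta,\mathfrak p)<\infty$ such that, for every $\varepsilon>0$, some $c>0$ and all large $n$,
\[
 \Pp\bigl(|\Gamma^\star/n-\gamma^\star|>\varepsilon\bigr)\le e^{-cn}.
\]
\end{theorem}

\begin{remark}[The values of the limits]
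The proofs do not give closed formulas for $\gamma$ or $\gamma^\star$. The constants are positive in the regimes covered by the lower bounds of \cite{MS,CHK} and \cite{Dom,DHJN}, respectively.
\end{remark}

\subsection{Outline of the proofs}

We show that fast mixing along one sequence of sizes rules out a deeper trap along any other sequence.

\paragraph{From long excursions to short paths.}
In a ferromagnet, the current generated by a monotone potential flows in one direction only. Mixing in time $t$ therefore gives paths of length at most $n$ with congestion about $t$. A bounded number of random configurations describes these paths up to a small error (Section~\ref{sec:paths}).

\paragraph{Changing the size of the graph.}
We partition a large graph at random into blocks of the desired size. In small batches, we delete edges and insert new ones inside the blocks, using the conditional law of the deleted edges. These conditional laws look the same in almost all blocks (Section~\ref{sec:stable}). Consequently the rewiring preserves local statistics and loses no entropy for any of the configurations (Section~\ref{sec:transfer}).

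\paragraph{Locating the trap.}
The transferred paths must start inside the trap that we want to exclude. After a few vertices are frozen, the chain started from $-\one$ is close to a local function of the graph and of recent noise (Section~\ref{sec:local}). Lying below this state is then a local condition, and the transfer preserves it.

\section{Applications to standard random graphs}

The cutwidth of a graph is the minimum, over orderings of its vertices, of the largest number of edges leaving an initial segment.

\begin{corollary}\label{cor:app}
Let $G_n$ be a uniform $d$-regular graph or the Erd\H{o}s--R\'enyi graph $G(n,d/n)$, with $d$ fixed. Let the fields be i.i.d., integrable and independent of $G_n$; constant fields are allowed. Then $n^{-1}\log\tmix$, $\Gamma^\star/n$ and $n^{-1}\operatorname{cutwidth}(G_n)$ converge in probability to constants.
\end{corollary}

Sections~\ref{sec:cells}--\ref{sec:local} develop the tools. The two theorems and the corollary are proved in Section~\ref{sec:proofs}.

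\section{Reduction to independent edges}\label{sec:cells}

Constants $c,C>0$ do not depend on the size of the graph. Neither does $\varpi(\delta)$, which denotes a quantity tending to zero with $\delta$.

Under \eqref{eq:ass}, $\log(1/\min\mu)=O(n)$. Hence $\log\tmix=\log\trel+O(\log n)$; see \cite{LP}. Also $\trel\ge1/n$.

Adding an edge multiplies $\mu$ and $\mathsf c$ by factors in $[e^{-2\beta},e^{2\beta}]$. So each of $\log\trel$, $\log Z$ and $\Phi$ changes by at most $4\beta$. Changing one field by $a$ likewise changes them by at most $4|a|$. Let $f$ be one of these three parameters. By the switching form of Azuma's inequality \cite[Theorem~2.19]{Wor}, $f(G_n)$ is within $\varepsilon n$ of its mean outside an event of probability $e^{-cn}$.

Moving one half-edge, or adding two, changes a uniform matching in boundedly many edges under the natural coupling. Thus, for two sets of degrees and fields,
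\begin{equation}\label{eq:lip}
 |\E f(G_n)-\E f(G_n')|\le C\sum_v\bigl(|d_v-d_v'|+|h_v-h_v'|\bigr).
\end{equation}

\paragraph{Marked graphs.}
Fix $\alpha>0$ and a finite set $\mathcal K$. Let $A_n$ consist of $\lfloor\alpha n\rfloor$ independent uniform elements $(u,v,\kappa)$ of $[n]^2\times\mathcal K$. We view these as oriented edges with marks, and call the elements of $[n]$ \emph{cells}.

\paragraph{Cell models.}
Fix a list $(d_i,h_i)_{i\le q}$ with $\mathsf d=\sum_id_i\ge1$. Each cell contains $q$ spins with these fields and numbers of half-edges. It also has $\mathsf d^2$ ports. Take $\alpha=\mathsf d/2$ and $\mathcal K=[\mathsf d^2]^2$, so that each edge of $A_n$ joins two ports. An edge is \emph{live} if each of its ends is alone at its port. In each cell, assign the first $\mathsf d$ live ends, in port order, to the half-edges. The edges with both ends assigned form a graph $G(A_n)$ on $qn$ spins, of maximum degree at most $\Delta=\max_id_i$.

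One edge of $A_n$ affects boundedly many edges of $G(A_n)$. Hence $f(G(A_n))$ is also exponentially concentrated.

\begin{lemma}\label{lem:reduce}
Theorems~\ref{thm:main} and~\ref{thm:barrier} hold if $n^{-1}\E f(G(A_n))$ converges in every cell model, for $f=\log\trel$ and $f=\Phi$ respectively.
\end{lemma}

\begin{proof}
Condition on the number of ends at each port, on the set of live ends and on the set of retained ends. The retained ends are then matched uniformly. Thus $G(A_n)$ is a configuration model given its degrees. The number of ends in a cell is asymptotically Poisson with mean $\mathsf d$, and $O(1)$ of them fail to be live on average. So a cell has $O(\sqrt{\mathsf d})$ unused half-edges on average.

Choose a list whose empirical law is within $\varepsilon$ of $\mathfrak p$, and repeat it until $\sqrt{\mathsf d}\le\varepsilon q$. By \eqref{eq:lip},
\[
 |\E f(G_n)-\E f(G(A_{\lfloor n/q\rfloor}))|\le C\varepsilon n+o(n).
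\]
Here the fewer than $q$ leftover vertices are isolated and removed, at cost $o(n)$. Let $\varepsilon\downarrow0$, and note that $\Hh(-\one)/n$ converges.
\end{proof}

\section{Increasing paths}\label{sec:paths}

In this section $G$ is a fixed graph on $n$ vertices. Configurations are ordered coordinatewise. Since $\beta>0$, the Glauber semigroup $P_t$ preserves monotone functions. The next lemma is a monotone version of the fact that mixing yields flows of low congestion~\cite{Sin}.

\begin{lemma}[Path shortening]\label{lem:short}
Let $\pi$ be a probability law with $\pi\le B\mu$. There is a random increasing single-flip path $\Gamma$ whose initial law is stochastically below $\pi$, whose final law is $\mu$, and which satisfies
\[
 \Pp(\sigma\in\Gamma)\le(1+4n\tmix)B\mu(\sigma)\qquad\text{for all }\sigma.
\]
\end{lemma}

\begin{proof}
Let $f$ be the projection in $L^2(\mu)$ of $\pi/\mu$ onto the cone of decreasing functions. Truncation preserves this cone, so $0\le f\le B$. Moreover $\langle\pi/\mu-f,g\rangle_\mu\le0$ for all decreasing $g$, including $g=\pm1$. Thus $f\mu$ is a probability law stochastically below $\pi$.

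The function $g=\int_0^\infty(P_tf-1)\,dt$ is decreasing, and $|g|\le2B\tmix$. The flow
\[
 \Theta(\sigma,\sigma')=\mathsf c(\sigma,\sigma')\bigl(g(\sigma)-g(\sigma')\bigr)
\]
is nonnegative on upward edges and has divergence $f\mu-\mu$. Start a path from $f\mu$. At $\sigma$, stop or move up to $\sigma'$ with probabilities proportional to $\mu(\sigma)$ and $\Theta(\sigma,\sigma')$. By induction on the number of plus spins, the path visits $\sigma$ with probability equal to $f\mu(\sigma)$ plus the inflow at $\sigma$. It therefore stops there with probability $\mu(\sigma)$. The bound follows from $\mathsf c(\sigma,\sigma')\le\mu(\sigma)$.
\end{proof}

\begin{lemma}\label{lem:mono}
The communication height $\Phi$ is attained by an increasing path.
\end{lemma}

\begin{proof}
Consider the dynamics with Hamiltonian $b\Hh$. The probability of hitting $\one$ before $-\one$ is increasing in the starting point. Hence the unit current from $-\one$ to $\one$ is a mixture of increasing paths. An optimal path shows that the effective conductance is at least $2^{-n-1}e^{-b\Phi}/Z$. The current through an edge at $\sigma$ is therefore at most $2^{n+1}e^{b(\Phi-\Hh(\sigma))}$. For large $b$, some path in the mixture avoids $\{\Hh>\Phi\}$.
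\end{proof}

\begin{lemma}[Poincar\'e bound along a chain]\label{lem:poin}
Assume bounded degrees and fields, and fix $k$ and $\delta$. Let $\sigma^{-1},\sigma^0,\dots,\sigma^k$ be random, with consecutive distances at most $\delta n$. Suppose that the law of $\sigma^i$ is at most $e^{wn}\mu$ for every $i\ge0$. Then, for large $n$ and every $F$,
\[
 \E\bigl(F(\sigma^{-1})-F(\sigma^k)\bigr)^2\le e^{(w+\varpi(\delta))n}\Ee(F).
\]
\end{lemma}

\begin{proof}
Join consecutive configurations by geodesics. An edge $\{\sigma,\sigma'\}$ is used only if some $\sigma^i$ with $i\ge0$ lies within $\delta n$ of $\sigma$. This ball has $\mu$-measure at most $e^{\varpi(\delta)n}\mathsf c(\sigma,\sigma')$. The path has length $O(n)$, so Cauchy--Schwarz gives the claim.
\end{proof}

\section{Stability under changes of a random partition}\label{sec:stable}

Let $N,L\to\infty$ with $L=o(N)$ and $\log N=o(L)$. Let $\Pi=(\Pi_v)_{v\le N}$ be i.i.d.\ uniform on $[L]$. Its level sets are the \emph{blocks}. Let $\omega$ be a random element independent of $\Pi$. The arrays considered below are functions of $(\omega,\Pi)$ that do not change when the block names are permuted.

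Norms of arrays use the uniform probability on the index set. Entries in a finite alphabet are identified with indicator vectors. We write $I$ for mutual information. The symbol $\int$ denotes the average over $(u,v)\in[N]^2$, and $\int_\Pi$ the average with $u$ uniform and $v$ uniform in the block of $u$.

\begin{definition}[Stability]
A \emph{shadow} is a variable $\widetilde\Pi$, coupled with $(\omega,\Pi)$, such that $(\omega,\widetilde\Pi)$ has the law of $(\omega,\Pi)$ and
\[
 \E\#\{v:\Pi_v\ne\widetilde\Pi_v\}=o(N),\qquad I(\omega;\Pi,\widetilde\Pi)=o(N).
\]
An \emph{advice} is any random variable $\mathfrak a$ with $N^{O(1)}$ possible values. An array $f$ is \emph{stable} if, for every shadow, there are an advice and an array $\widetilde f=\widetilde f(\omega,\widetilde\Pi,\mathfrak a)$ with $\E\|f-\widetilde f\|_1\to0$.
\end{definition}

Stability passes to subsequences and to bounded uniformly continuous functions of the entries.

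\begin{lemma}[Equidistribution among blocks]\label{lem:equi}
If $f=(f_v)_{v\le N}$ is stable, $\E\|f\|_2^2=O(1)$ and $\bar f=N^{-1}\sum_vf_v$, then
\[
 \E\frac1N\sum_{\ell\le L}\Bigl|\sum_{v:\Pi_v=\ell}(f_v-\bar f)\Bigr|\longrightarrow0.
\]
\end{lemma}

\begin{proof}
By truncation, assume that $f$ is bounded. Let $S_\ell\in\{\pm1\}$ be the sign of the inner sum. Given $\omega$, the vector $S$ is exchangeable. We use Marton's coupling~\cite{Mar} to construct a shadow independent of $(\omega,S)$.

Let $q_v$ be the law of $\Pi_v$ given $(\omega,S,\Pi_{<v})$. Let $t_v$ be its total variation distance from the uniform law $\mathsf u$. The chain rule gives $\sum_v\E\KL(q_v\|\mathsf u)\le L\log2$. Hence $N^{-1}\sum_v\E t_v\le\delta:=\sqrt{L/N}$. Given $(\omega,\Pi)$, and independently over $v$, keep $\widetilde\Pi_v=\Pi_v$ with probability $\min\{1,(\mathsf u/q_v)(\Pi_v)\}$. Otherwise draw $\widetilde\Pi_v$ from $(\mathsf u-q_v)_+/t_v$. Then $\widetilde\Pi$ is i.i.d.\ uniform given $(\omega,S)$, and coordinate $v$ changes with probability $\E t_v$.

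Compare this kernel with the one that resamples each coordinate uniformly with probability $\delta$, which does not involve $\omega$. Each new value has probability at most $1/(Lt_v)$ under the first kernel and $\delta/L$ under the second. By concavity,
\[
 I(\omega;\Pi,\widetilde\Pi)=I(\omega;\widetilde\Pi\mid\Pi)
 \le\sum_v\Bigl(\log\frac1{1-\delta}+\E\,t_v\log\frac1{\delta t_v}\Bigr)=o(N).
\]
Thus $\widetilde\Pi$ is a shadow. Take a bounded approximation $\widetilde f$. The quantity in the lemma equals $\E\sum_\ell S_\ell c_\ell(\mathfrak a)+o(1)$, where
\[
 c_\ell(\mathfrak a)=\frac1N\sum_{v:\widetilde\Pi_v=\ell}\Bigl(\widetilde f_v-\frac1N\sum_u\widetilde f_u\Bigr).
\]
Condition on $(\omega,\widetilde\Pi)$ and fix a possible value of the advice. The $c_\ell$ are then constants with sum zero, and $S$ is exchangeable. Given $\sum_\ell S_\ell$, expose $S$ in decreasing order of $|c_\ell|$. The martingale increments are at most $4|c_\ell|$, and $|c_\ell|$ is at most $C/N$ times the size of the block. Azuma's inequality and a union bound over the values of the advice give
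\[
 \E\max_{\mathfrak a}\sum_\ell S_\ell c_\ell(\mathfrak a)\le C\sqrt{(\log N)/L}\longrightarrow0.\qedhere
\]
\end{proof}

Consequently, if $f$ is stable with values in a fixed compact subset of a Euclidean space, and $g$ is continuous, then
\begin{equation}\label{eq:flat}
 \E\Bigl|\int_\Pi g(f_u,f_v)-\int g(f_u,f_v)\Bigr|\longrightarrow0.
\end{equation}
For product functions this follows from the lemma, and in general from the Stone--Weierstrass theorem. A finite net shows that $g$ may be random within a compact family.

An \emph{observation} is a tuple consisting of $\Pi$, a function of $\omega$, finitely many stable strings of length $O(N)$ over fixed finite alphabets, and a variable with $N^{O(1)}$ values.

\begin{lemma}[Predictions are stable]\label{lem:pred}
Let $O$ be an observation. For $l\le CN$, let $\xi_l=(X_l,s_l)$, where $X_l$ is a function of $\omega$ and $(s_l)$ is a stable string over a fixed finite alphabet. Let $p_l$ be the law of $\xi_{l+1}$ given $(O,\xi_{\le l})$. For every shadow there are an advice and laws $\widetilde p_l=\widetilde p_l(\omega,\widetilde\Pi,\mathfrak a)$ with
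\[
 \sum_l\E\|p_l-\widetilde p_l\|_{\rm TV}=o(N).
\]
\end{lemma}

\begin{proof}
Let $\mathfrak a$ contain the advice for all the strings and the last component of $O$. Define $\widetilde O$ and $\widetilde\xi$ by replacing $\Pi$ with $(\widetilde\Pi,\mathfrak a)$ and each string with its approximation. Let $\widetilde p_l$ be the law of $\widetilde\xi_{l+1}$ given $(\widetilde O,\widetilde\xi_{\le l})$.

Let $R$ consist of $\Pi,\widetilde\Pi,\mathfrak a$ and the list of positions where a string differs from its approximation, with both values. This list has entropy $o(N)$, so $I(R;\omega)=o(N)$. Since $(O,\xi)$ is a function of $(\omega,\Pi)$,
\[
 \sum_lI(R;\xi_{l+1}\mid O,\xi_{\le l})\le I(R;\omega\mid\Pi)\le I(R;\omega)=o(N).
\]
The same bound holds with tildes, conditioning on $(\widetilde\Pi,\mathfrak a)$. By Pinsker's inequality, adding $R$ to the conditioning changes both sequences of predictions by $o(1)$ on average. Once $R$ is added, the two conditioning $\sigma$-fields coincide. Finally, $\sum_l\Pp(\xi_l\ne\widetilde\xi_l)=o(N)$.
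\end{proof}

Let $O$ be an observation, and let $\tau:[N]\to\Tt$ be stable, with $\Tt$ fixed and finite. Let $z_1,z_2,\dots$ be uniform cells, included in $\omega$ and independent of each other and of $(O,\tau)$. Fix $\lambda>0$ and take $J$ independent and uniform on $\{0,\dots,\lfloor\lambda N\rfloor\}$. Set
\[
 O^+=\bigl(O,J,(z_l,\tau_{z_l})_{l\le J}\bigr),\qquad m_v=\Pp(\tau_v=\cdot\mid O^+).
\]
We call the added data \emph{revealed labels}. Part (ii) below is the pinning lemma of \cite{Mon,RT}, adapted to pairs in one block.

\begin{lemma}[Revealing labels]\label{lem:pin}
\leavevmode
\begin{enumerate}
\item[(i)] Equation \eqref{eq:flat} holds with $f=m$.
\item[(ii)] $\E\int\|\Pp((\tau_u,\tau_v)=\cdot\mid O^+)-m_u\otimes m_v\|_{\rm TV}\to0$, and the same holds with $\int_\Pi$.
\item[(iii)] Suppose that $(O,\tau,Y)$ is independent of $(J,(z_l))$ and $I(\tau;Y\mid O)=O(1)$. Then adding $Y$ to $O$ changes $m$ by $o(1)$ in expected $L^1$ norm.
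\end{enumerate}
\end{lemma}

\begin{proof}
Let $m^l$ be the array of marginals after $l$ labels have been revealed. It is a martingale, so $\E\|m^l\|_2^2$ is increasing and bounded. Given any subsequence, pass to a further one on which $s\mapsto\E\|m^{\lfloor sN\rfloor}\|_2^2$ converges. Let $s$ be a continuity point of the limit. For any shadow, Lemma~\ref{lem:pred} approximates $m^l$ for some $l=sN+o(N)$, and $m^l-m^{\lfloor sN\rfloor}\to0$ in $L^2$. Thus $m^{\lfloor sN\rfloor}$ is stable. Integrating \eqref{eq:flat} over $s$ proves (i).

For each $u$, the chain rule gives
\[
 \sum_lI\bigl(\tau_u;\tau_{z_{l+1}}\mid O,z_{\le l+1},\tau_{z_1},\dots,\tau_{z_l}\bigr)\le\log|\Tt|.
\]
So the conditional mutual information of a uniform pair has mean $O(1/N)$. Blocks smaller than $N/(2L)$ have vanishing expected total mass. On the other blocks, the measure defining $\int_\Pi$ has density at most $2L$. Since $L=o(N)$, Pinsker's inequality gives (ii). The same chain rule, with $Y$ in place of $\tau_u$ and upper bound $I(\tau;Y\mid O)$, gives (iii).
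\end{proof}

The observation may depend on $N$ arbitrarily. These conclusions are therefore uniform over observations formed from initial segments of given strings.

\section{Transfer between graph sizes}\label{sec:transfer}

Let $y$ label the cells of a marked graph $A$ by elements of a finite alphabet. A \emph{local function} $\varphi(A,y,v)$ is a bounded function of the isomorphism type of the labelled ball of some fixed radius around $v$. Write $\bar\varphi(A,y)$ for its average over $v$.

\begin{definition}[Profiles]
A \emph{profile} consists of finite alphabets $\mathcal Y_0,\dots,\mathcal Y_k$, numbers $a_0,\dots,a_k$, and finitely many local functions $\varphi$ with targets $\theta_\varphi$. A graph $A$ on $n$ cells \emph{realizes it within $\varepsilon$} if there is a random labelling $y=(y^0,\dots,y^k)$, with $y^i\in\mathcal Y_i^n$, such that for all $\varphi$ and $i$,
\[
 \bar\varphi(A,y)\le\theta_\varphi+\varepsilon\ \text{ a.s.},
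 \qquad \max_x\Pp(y^i=x)\le e^{-(a_i-\varepsilon)n}.
\]
\end{definition}

\begin{theorem}[Transfer]\label{thm:transfer}
Suppose that, along some sequence $N\to\infty$, the graph $A_N$ realizes a profile within $o(1)$ with probability at least $e^{-o(N)}$. Then, for every $\varepsilon>0$, some $c>0$ and all large $n$, the graph $A_n$ realizes it within $\varepsilon$ with probability at least $1-e^{-cn}$.
\end{theorem}

Without the entropy constraints, this is a statement of local--global type in the sense of \cite{HLS}. The application to mixing needs all $k+1$ entropy constraints at once.

\subsection{Preparation}

Call a local function of radius $r$ \emph{truncated} if it is set to zero whenever a cell within distance $r$ has degree above a constant $d_*$. For such a function, one edge or label affects $n\bar\varphi$ by $O(1)$. For large $d_*$, truncation affects an arbitrarily small fraction of cells, outside an exponentially unlikely event. After relaxing the targets slightly, we may assume that all the functions are truncated. Then $\delta n$ \emph{edits}, meaning insertions or deletions of edges or isolated cells, change the tolerance by at most $C\delta$.

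Suppose that the theorem fails for some $\varepsilon_0$. Let $\mathcal B_n$ be the set of graphs that do not realize the profile within $\varepsilon_0$. Then $\Pp(A_n\in\mathcal B_n)\ge e^{-o(n)}$ along a sequence of $n$. For each such $n$, choose $N\ge n^2$ from the given sequence and set $L=\lfloor N/n\rfloor$. Section~\ref{sec:stable} applies, and $N/L\sim n$. We pass to subsequences finitely many times without comment.

Condition $A_N$ on realizing the profile and sample $y$. Condition further on the most likely empirical distribution of $y$. Permute the cells and the edges $e_1,\dots,e_{\lfloor\alpha N\rfloor}$ at random. Each $y^i$ is now uniform on a type class, of size $e^{\mathsf h_iN+o(N)}$ say.

New edges will come from \emph{candidates} $c_l=(u_l,\prec_l,\kappa_l)$. These consist of a cell, an ordering of $[N]$ and a mark, all independent and uniform. The proposed edge is $\hat e_l=(u_l,v_l,\kappa_l)$, where $v_l$ is the $\prec_l$-first cell in the block of $u_l$. A bit $b_l$ will record whether it is accepted. All randomness except $\Pi$ is included in $\omega$. From now on, $\int$ and $\int_\Pi$ also average over the mark.

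We choose four parameters in order: $\zeta$ small, $\Lambda$ large, $\eta$ small and an integer $D\ge\Lambda$. The last is so large that, on $[0,\Lambda]$,
\begin{equation}\label{eq:D}
 \mathfrak k(x):=D\,\KL\bigl({\rm Ber}(x/D)\,\|\,{\rm Ber}(1/D)\bigr)\le\mathfrak f(x)+\eta,
 \qquad \mathfrak f(x):=x\log x-x+1.
\end{equation}
Under the reference law $Q$, edges and candidates are uniform, bits are ${\rm Ber}(1/D)$, and all are independent. For a collection $Y$ of these variables, write
\[
 \Ll(Y\mid O)=\log\frac{\Pp(Y\mid O)}{Q(Y)}.
\]
We use two elementary facts. The negative part of $\Ll$ has mean at most one. By Bayes' formula, adding a variable with $M$ values to $O$ changes $\Ll$ by at most $2\log M$ in $L^1$.

Put $K_\varnothing=0$ and $K_{y^i}=\mathsf h_i-a_i$. The hypothesis gives, for $x\in\{\varnothing,y^0,\dots,y^k\}$,
\begin{equation}\label{eq:initial}
 \Ll\bigl((e_l)\mid x,\Pi\bigr)\le(K_x+o(1))N,
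 \qquad \Ll\bigl((e_l)\mid y,\Pi\bigr)\le CN.
\end{equation}

\subsection{One stage of rewiring}

The current data $Y$ consist of old edges $e_1,\dots,e_{m'}$ and a list of pairs $(c_l,b_l)$. The current graph contains these old edges and the accepted proposals. We maintain two properties:
\begin{enumerate}
\item[(a)] the string of bits is stable;
\item[(b)] the old edges are exchangeable given $y$, $\Pi$ and the pairs.
\end{enumerate}
Initially there are no pairs. We perform the following stage as long as $m'\ge2\eta N$.

\step{Step 1: Choosing the edges to replace.}
Let $Z_t$ consist of $y$, $\Pi$, the pairs and $e_{\le t}$. For $t<m'$, let $W_t$ be the density of $e_{m'}$ given $Z_t$, relative to the uniform law. This is a martingale in $t$. By (b), it is also the conditional density of $e_{t+1}$. Put $V_t=W_t\wedge\Lambda$ and $g(t)=\E\int\sqrt{W_t}$. The function $g$ is decreasing, with values in $[0,1]$. For $a>0$ and $b\ge0$,
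\[
 (a\wedge\Lambda-b\wedge\Lambda)^2\le4\Lambda^{3/2}(\sqrt a-\sqrt b)^2/\sqrt a.
\]
Together with the martingale property, this yields
\begin{equation}\label{eq:hell}
 \E\|V_t-V_s\|_2^2\le8\Lambda^{3/2}\bigl(g(s)-g(t)\bigr),\qquad s\le t.
\end{equation}

Let $i_*=\lceil8\Lambda^{3/2}\eta^{-2}\rceil$. On one of the intervals $[m'-\eta^iN,m'-\eta^{i+1}N]$, $1\le i\le i_*$, the function $g$ drops by at most $1/i_*$. Choose $j$ in this interval with $m'-j\ge\eta^iN/2$, such that $j/N$ tends to a continuity point of a subsequential limit of $g(\lfloor\cdot\,N\rfloor)$. By Lemma~\ref{lem:pred} and \eqref{eq:hell}, the array $V:=V_j$ is stable.

Let $j+w$ be the last integer of the interval. We shall replace the \emph{window} $e_{j+1},\dots,e_{j+w}$ and discard all later old edges. At most $4\eta w$ edges are discarded. Since $\eta^{i_*}N/3\le w\le\eta N$, the number of stages is bounded independently of $N$.

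Set $\vartheta=\E\int(W_j-\Lambda)_+$. Since $\int W_t=1$, for $j\le t<j+w$ we have
\begin{equation}\label{eq:WV}
 \E\int(V-W_t)_+\le\eta,\qquad \E\int(W_t-V)_+\le\vartheta+\eta.
\end{equation}

\step{Step 2: A stable regular partition.}
An \emph{$M$-step function} depends only on the mark and on the classes of $u$ and $v$ in some partition into $M$ classes. Fix any function $M(\cdot)$. We claim that there is a stable labelling $\tau:[N]\to\Tt$, with $|\Tt|$ bounded, such that the average $\Psi$ of $V$ over pairs of label classes satisfies
\begin{equation}\label{eq:reg}
 \E\sup_F\Bigl|\int(V-\Psi)F\Bigr|\le4\eta.
\end{equation}
The supremum is over $M(|\Tt|)$-step functions with $|F|\le1$. We take $M(\cdot)$ large enough for the step functions in Lemmas~\ref{lem:stats} and~\ref{lem:lik}.

We follow the spectral proof of the regularity lemma; see \cite{Sze}. For each mark, regard $V$ as an operator with singular value decomposition $\sum_is_if_i\otimes g_i$. Split it as $V^1+V^2+V^3$ at ranks $\mathsf r<\mathsf r'$. The vectors $s_if_i=Vg_i$ and $s_ig_i=V^{\mathsf T}f_i$ are bounded by $\Lambda$. Let $\tau_u$ record their values at $u$ for $i\le\mathsf r$, rounded to a grid of mesh $\eta/\sqrt{\mathsf r}$ with a fresh uniform offset.

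The contributions of $V^1,V^2,V^3$ to the supremum are at most $2\eta$, $\|V^2\|_2$ and $2\Lambda\sqrt{M(|\Tt|)/\mathsf r'}$. The last bound uses that an $M$-step function bounded by one has trace norm at most $\sqrt M$. It is below $\eta$ if $\mathsf r'$ is large in terms of $\mathsf r$. Since $\sum_is_i^2\le\Lambda^2$, one of boundedly many successive choices of $(\mathsf r,\mathsf r')$ has $\E\|V^2\|_2\le\eta$. This proves \eqref{eq:reg}.

To check stability, approximate $V$ by $\widetilde V\in[0,\Lambda]$ for a given shadow. Then $\|Vg_i-\widetilde Vg_i\|_2\to0$ in mean. The image of the unit ball under $\widetilde V$ has a $\delta$-net whose size depends only on $\delta$ and $\Lambda$. Let $\delta\to0$ slowly, and let the advice name the nearest net point. Treat $V^{\mathsf T}f_i$ in the same way. Because of the random offset, rounding preserves the approximation. So $\tau$ is stable.

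Round $\Psi$ down to multiples of $1/N$, which changes the estimates by $o(1)$. Then $\Psi(u,v,\kappa)=\psi(\tau_u,\tau_v,\kappa)$, where the table $\psi$ has $N^{O(1)}$ possible values.

\step{Step 3: Inserting edges.}
Draw $Dw$ fresh candidates and fresh uniform variables $U_l$ on $[0,1]$. Set $b_l=\one\{U_l\le\Psi(\hat e_l)/D\}$. The new data $Y'$ consist of $e_{\le j}$ and all the pairs. Property (b) persists because $V$ is a symmetric function of $e_{\le j}$.

For (a), include $\psi$ in the advice and recompute the bits from $\widetilde\Pi$ and $\widetilde\tau$. A proposal or a bit changes only if one of $u_l,v_l,\widetilde v_l$ is a cell where $\Pi$ or $\tau$ changes. There are $o(N)$ such cells in mean. Each of the three sequences is i.i.d.\ uniform, so the sum of its squared multiplicities has mean $O(N)$. By Cauchy--Schwarz, $o(N)$ proposals and bits change in mean. This proves (a). It also shows that truncated local functions of the current graph are stable.

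\subsection{Estimates for the rewiring}

\begin{lemma}[The truncated mass]\label{lem:mass}
Summing over all stages, $\sum w\vartheta\le CN/\log\Lambda$ for large $N$, with $C$ independent of the four parameters.
\end{lemma}

\begin{proof}
By convexity,
\[
 \E\Ll(\text{window}\mid Z_j)\ge w\,\E\int\mathfrak f(W_j)\ge w\Bigl(\E\int\mathfrak f(V)+\vartheta\log\Lambda\Bigr).
\]
For the new pairs, conditioning also on $(\tau,\psi)$ can only increase the mean of $\Ll$. Then \eqref{eq:flat}, \eqref{eq:D} and Jensen's inequality give
\[
 \E\Ll(\text{new pairs}\mid Z_j)\le w\,\E\int_\Pi\mathfrak k(\Psi)\le w\Bigl(\E\int\mathfrak f(V)+\eta+o(1)\Bigr).
\]
Discarding edges does not increase relative entropy. So a stage lowers $\E\Ll(Y\mid y,\Pi)$ by at least $w(\vartheta\log\Lambda-\eta)-o(N)$. This quantity is nonnegative and starts below $CN$.
\end{proof}

\begin{lemma}[Local statistics]\label{lem:stats}
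A stage changes each $N\bar\varphi$ by at most $C(\vartheta+\Lambda^2\eta)w+o(N)$ in $L^1$, with $C$ depending only on $\varphi$.
\end{lemma}

\begin{proof}
Consider the graph after the deletions and before the insertions. Explore it from $u$ to depth $2r+2$, stopping at cells of degree above $d_*$. Let $\tau'_u$ be the labelled type found. This is a stable labelling with a fixed finite alphabet.

Add either the window or the accepted proposals, one edge at a time. An edge $(u,v,\kappa)$ changes $N\bar\varphi$ by $O(1)$. The change equals a fixed function $F(\tau'_u,\tau'_v,\kappa)$ unless one of two events occurs: the two explorations share a cell of degree at most $d_*$, or such a cell in one of them meets a previously added edge. Each cell of degree at most $d_*$ lies in boundedly many explorations. By $w\le\eta N$, \eqref{eq:WV} and $V,\Psi\le\Lambda$, the expected number of exceptional edges is at most $C(\vartheta+\Lambda^2\eta)w+o(N)$ in both cases. For the proposals we also use that typical block sizes tend to infinity.

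Up to martingale errors of order $\sqrt N$, the sums of $F$ over the two sets of edges are $\sum_t\int W_tF$ and $w\int_\Pi\Psi F$. By \eqref{eq:WV}, \eqref{eq:reg} and \eqref{eq:flat}, both are within $C(\vartheta+\eta)w+o(N)$ of $w\int\Psi F$ in $L^1$. The discarded edges contribute $O(\eta w)$.
\end{proof}

The next estimate is the central one. The new edges were sampled using all of $y$, and it says that they do not increase the likelihood ratio for an observer who sees only a part of $y$.

\begin{lemma}[Likelihood ratios]\label{lem:lik}
For $x\in\{\varnothing,y^0,\dots,y^k\}$,
\[
 \E\bigl(\Ll(Y'\mid x,\Pi)-\Ll(Y\mid x,\Pi)\bigr)_+
 \le\bigl(\zeta+\vartheta\log(1/\zeta)+C_{\zeta,\Lambda}\,\eta\bigr)w+o(N).
\]
\end{lemma}

\begin{proof}
Let $E$ be the event that the difference is positive. Choose $\lambda>0$ with $\lambda N\log|\Tt|\le\eta w$. Let $O_{0,0}$ consist of $x$, $\Pi$, the data common to $Y$ and $Y'$, the variables $\one_E$ and $\psi$, and revealed labels as in Lemma~\ref{lem:pin}. Let $O_{a,b}$ contain in addition the first $a$ window edges and the first $b$ new pairs. Let $\Ll_{a,b}$ be the log-likelihood ratio of these additional variables given $O_{0,0}$.

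By the chain rule and the two elementary facts about $\Ll$, the quantity to be bounded is at most
\[
 \E\one_E(\Ll_{0,Dw}-\Ll_{w,0})+4\eta w+o(N).
\]
With $b=b(a)=D(w-1-a)$, we have
\begin{equation}\label{eq:tele}
 \Ll_{0,Dw}-\Ll_{w,0}=\sum_{a=0}^{w-1}\bigl[(\Ll_{a,b+D}-\Ll_{a,b})-(\Ll_{a+1,b}-\Ll_{a,b})\bigr].
\end{equation}
Let $m$ be the array of marginals of $\tau$ given $O_{a,b}$, and set
\[
 F(u,v,\kappa)=\sum_{s,s'\in\Tt}\psi(s,s',\kappa)m_u(s)m_v(s')\in[0,\Lambda].
\]
In the rest of the proof, $o(1)$ denotes an error that vanishes on average over $a$.

\step{The deleted edge.}
Write $e=e_{j+a+1}$. The increment $\Ll_{a+1,b}-\Ll_{a,b}$ is the logarithm of the conditional density of $e$ given $O_{a,b}$. Comparing this density with $F+\zeta$ through $\log z\ge1-1/z$ gives
\[
 \E\one_E(\Ll_{a+1,b}-\Ll_{a,b})\ge\E\one_E\Bigl[\log\bigl(F(e)+\zeta\bigr)+1-\int(F+\zeta)\Bigr].
\]
Given $Z_{j+a}$, $\tau$, $\psi$, all new pairs and the revealed labels, the edge $e$ has density $W_{j+a}$. Indeed, everything after $Z_{j+a}$ in this list is a function of $Z_j$ and fresh randomness. Conditioning also on $\one_E$ changes these laws by a total relative entropy of at most $\log2$, summed over $a$. Hence
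\[
 \E\one_E\log\bigl(F(e)+\zeta\bigr)=\E\one_E\int W_{j+a}\log(F+\zeta)+o(1).
\]
We now make three replacements. By \eqref{eq:WV}, replacing $W_{j+a}$ with $V$ costs at most $(\vartheta+\eta)\log(1/\zeta)+\eta\log(\Lambda+1)$. Rounding $m$ approximates $\log(F+\zeta)$ within $\eta$ by a step function, whose number of classes depends only on $|\Tt|,\zeta,\Lambda,\eta$. So \eqref{eq:reg} replaces $V$ with $\Psi$ at cost $C_{\zeta,\Lambda}\eta$. Finally, conditioning on $O_{a,b}$ and using Lemma~\ref{lem:pin}(ii) replaces $\Psi$ with $F$. We obtain
\begin{equation}\label{eq:old}
 \E\one_E(\Ll_{a+1,b}-\Ll_{a,b})\ge\E\one_E\int\mathfrak f(F)-\zeta-\vartheta\log(1/\zeta)-C_{\zeta,\Lambda}\eta-o(1).
\end{equation}

\step{The inserted pairs.}
Condition on $y$, $\Pi$, all old edges, $\tau$, $\psi$, the revealed labels and the preceding pairs. The next candidate is then uniform, and its bit has mean $\Psi(\hat e)/D$. Adding $\one_E$ again changes these laws by a total relative entropy of at most $\log2$. Average over the variables not in $O_{a,b'}$. On average over $b'$, the candidate contributes $o(1)$ to the relative entropy, and its bit has conditional mean $\E[\Psi\mid O_{a,b'}](\hat e)/D+o(1)$ in $L^1$. The relative entropy of a bit is a bounded continuous function of its mean. Thus, for $b\le b'<b+D$,
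\[
 \E\one_E(\Ll_{a,b'+1}-\Ll_{a,b'})=\frac1D\,\E\one_E\int_\Pi\mathfrak k\bigl(\E[\Psi\mid O_{a,b'}]\bigr)+o(1).
\]
The pairs $b+1,\dots,b'$ carry conditional information at most $(D+1)\log2$ about $\tau$. Indeed, they contain at most $D$ bits, and their candidates become dependent on $\tau$ only through the conditioning on $\one_E$. Parts (ii) and (iii) of Lemma~\ref{lem:pin} therefore replace the conditional expectation with $F$. Part (i) replaces $\int_\Pi$ with $\int$. By \eqref{eq:D},
\begin{equation}\label{eq:new}
 \E\one_E(\Ll_{a,b+D}-\Ll_{a,b})\le\E\one_E\int\mathfrak f(F)+\eta+o(1).
\end{equation}
Substituting \eqref{eq:old} and \eqref{eq:new} into \eqref{eq:tele} proves the lemma.
\end{proof}

\subsection{Extracting a block: Proof of Theorem~\ref{thm:transfer}}

After the last stage, discard the remaining old edges. The resulting graph $A'$ has no edges between blocks. Fix a small $\varepsilon>0$. By \eqref{eq:initial} and Lemmas~\ref{lem:mass}--\ref{lem:lik}, we can choose $\zeta$, then $\Lambda$, then $\eta$, so that for large $N$,
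\[
 \E\bigl(\bar\varphi(A',y)-\theta_\varphi\bigr)_+\le\varepsilon^2,
 \qquad
 \E\bigl(N^{-1}\Ll(\text{pairs}\mid x,\Pi)-K_x\bigr)_+\le\varepsilon^2.
\]

We next localize the likelihood ratio to one block. Let $p_l^x$ be the law of $b_l$ given $x$, $\Pi$, all candidates and the earlier bits. Put $\rho_l^x=\log(p_l^x(b_l)/Q(b_l))$, so that $\Ll(\text{pairs}\mid x,\Pi)=\sum_l\rho_l^x$. By Lemma~\ref{lem:pred}, the bounded array $\rho_l^x\vee(-M)$ is stable for every constant $M$. Each entry exceeds $\rho_l^x$ by at most $e^{-M}$ in mean.

Take $M$ large and apply Lemma~\ref{lem:equi} to the array $v\mapsto\sum_{l:u_l=v}(\rho_l^x\vee(-M))$. Apply it also to the local functions and to the labels $y$. By symmetry between blocks, there is an event $\mathcal G$ of probability at least $1-C\varepsilon$ on which the first block has the following properties:
\begin{itemize}
\item it has $n+o(n)$ cells, and its averages satisfy $\bar\varphi\le\theta_\varphi+\varepsilon$;
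\item the restriction of $y^i$ lies in a type class of size at least $e^{(\mathsf h_i-\varepsilon)n}$, for every $i$;
\item $\sum_{l:\Pi_{u_l}=1}\rho_l^x\le(K_x+\varepsilon)n$ for every $x\in\{\varnothing,y^0,\dots,y^k\}$.
\end{itemize}

Let $A^1$ be the graph on the first block, with its cells renumbered in order. Let $R$ be its law when all bits are independent ${\rm Ber}(1/D)$. For fixed $x$, generate the bits sequentially, using ${\rm Ber}(1/D)$ in the first block and $p_l^x$ elsewhere. Under this modified law, $A^1$ has law $R$ and is independent of $x$ given $\Pi$. On $\mathcal G$, the true law has density at most $e^{(K_x+\varepsilon)n}$ with respect to it. Also, $y$ is exchangeable and independent of $\Pi$. Hence, for every graph $A$ and labelling $z$,
\begin{equation}\label{eq:block}
 \Pp(A^1=A,\mathcal G)\le e^{\varepsilon n}R(A),
 \qquad
 \Pp(A^1=A,\ y^i|_{A^1}=z,\ \mathcal G)\le e^{-(a_i-2\varepsilon)n}R(A).
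\end{equation}

Under $R$, the numbers of cells and edges are binomial, with means $n+o(n)$ and $(\alpha-O(\eta)+o(1))n$. Given these numbers, the edges are independent and uniform. Moreover, bounded differences and $\Pp(A_n\in\mathcal B_n)\ge e^{-o(n)}$ show that the edit distance from $A_n$ to $\mathcal B_n$ is exponentially concentrated at $o(n)$. Fix $\delta>0$. Once $\eta$ is small, $A^1$ is therefore within $\delta n$ edits of $\mathcal B_n$ outside a set of $R$-measure $e^{-c(\delta)n}$.

Take $\varepsilon<c(\delta)$. By the first bound in \eqref{eq:block}, this exceptional set contributes $o(1)$ to $\Pp(\mathcal G)$. So some graph $A$ within $\delta n$ edits of $\mathcal B_n$ satisfies $\Pp(A^1=A,\mathcal G)\ge R(A)/2>0$. By the second bound, the conditional law of the labels given this event realizes the profile on $A$ within $3\varepsilon$. Then a member of $\mathcal B_n$ realizes it within $3\varepsilon+C\delta$. For small $\delta$ and $\varepsilon$ this is below $\varepsilon_0$, a contradiction.\qed

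\subsection{The form used for Gibbs measures}

Fix a cell model. A spin configuration is a labelling by $\{\pm1\}^q$, and $\Hh/n$ is the average of a local function.

First, $z=\lim n^{-1}\E\log Z$ exists. To see this, let $z$ be the limit superior and work along a sequence attaining it. Condition $\mu$ on the most likely value of $\lfloor\Hh\rfloor$. Along a subsequence, and with probability at least $1/(Cn)$, this realizes a profile with constraint $\Hh/n\le\theta$ and entropy $z+\theta$, for some $\theta$. Any graph realizing this profile within $\varepsilon$ has $\log Z\ge(z-2\varepsilon)n$. Theorem~\ref{thm:transfer} gives the claim.

\begin{corollary}\label{cor:gibbs}
Let $\nu$ be a law with full support on a finite set. Theorem~\ref{thm:transfer} remains true for labellings $(\chi,\sigma^0,\dots,\sigma^k)$ when the entropy constraints are replaced by
\[
 \Pp(\chi=\cdot)\le e^{\varepsilon n}\nu^{\otimes n},
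 \qquad \Pp(\sigma^i=\cdot)\le e^{(w_i+\varepsilon)n}\mu.
\]
We call $w_i$ the \emph{cost} of $\sigma^i$.
\end{corollary}

\begin{proof}
Condition on the integer parts of $-\log\nu^{\otimes N}(\chi)$ and of the energies $\Hh(\sigma^i)$. This costs a polynomial factor. Along a subsequence, these values divided by $N$ converge, say to $\theta$ and $\theta_i$. Add them as targets, and take entropies $\theta$ and $z+\theta_i-w_i$. Apply the theorem, using the exponential concentration of $n^{-1}\log Z$ at $z$ at both sizes.
\end{proof}

\section{Locality of metastable states}\label{sec:local}

Fix a cell model and $p\in(0,1/4)$. Draw $\theta$ uniformly from $[-p/2,p/2]$. Independently given $\theta$, \emph{freeze} all spins of a cell at $+1$ with probability $p+\theta$, or at $-1$ with probability $p-\theta$. Let $\mu'$ be $\mu$ conditioned on the frozen spins.

We use a chain that runs in rounds. In each round, every spin receives a \emph{seed}, consisting of a fair bit and a uniform variable. An unfrozen spin is updated if its bit is one and the bits of all its neighbours, other than itself, are zero. The update is the usual monotone heat-bath rule. Only finitely many thresholds occur in this rule, so the seeds may be taken in a finite alphabet. A round resamples an independent set. It is therefore monotone and reversible for $\mu'$. Let $X_t$ be this chain, with all unfrozen spins started at $-1$.

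Two copies with the same seeds have the following property:
\begin{equation}\label{eq:coal}
 \text{from distance }j,\text{ they coalesce within }\Delta+1\text{ rounds with probability at least }e^{-Cj}.
\end{equation}
Indeed, split the disagreements into $\Delta+1$ independent sets. In each round, force one set to $+1$ and give bit zero to all other spins in or adjacent to the disagreement set.

Let $\chi_v$ record the freezing status of cell $v$ and its seeds in the last $T$ rounds before time $t$. A \emph{rule} is a local function $\phi(A,\chi,v)\in\{\pm1\}^q$ that equals $\one$ whenever a cell within its radius has degree above some constant. Changing one $\chi_v$ changes boundedly many outputs of a rule.

\begin{lemma}[Locality]\label{lem:local}
For every $p$ and $\varepsilon>0$, there are $T$ and a finite set of rules such that, for all large $n$ and all $t\ge T$,
\[
 \E\min_\phi d\bigl(X_t,\phi(A_n,\chi)\bigr)\le\varepsilon n.
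\]
\end{lemma}

The proof follows the principle, due to Friedgut~\cite{Fri}, that symmetry and bounded influence force locality. Its constants may depend on $p$.

\begin{proof}
\emph{Step 1: Bounded influence.}
For a set $S$ of cells, let $X^{S,\pm}$ be the chain with $S$ frozen at $\pm1$. Put $D_v(s)=\E[d(X_s^{v,+},X_s^{v,-})\mid A_n,\theta]$. By Russo's formula, $\sum_vD_v(s)$ is the derivative in $\theta$ of the expected number of plus spins at time $s$. Hence $\E\sum_vD_v(s)\le qn/p$ for every $s$. Change the signs on $S$ one at a time. Each prescribed sign has probability at least $p/2$, so
\begin{equation}\label{eq:sand}
 \E\bigl[d(X_s^{S,+},X_s^{S,-})\mid A_n,\theta\bigr]\le(2/p)^{|S|}\sum_{v\in S}D_v(s).
\end{equation}
Any modification of the updates inside $S$ gives a chain lying between $X^{S,-}$ and $X^{S,+}$.

Let $X^e$ be the chain after the edge $e$ of $A_n$ is resampled. Let $S_e$ be the set of cells containing a spin whose neighbours change. Its size is bounded. Given $A_n$, each cell belongs to $S_e$ for a bounded expected number of edges $e$. This is because ports carrying more than three ends play no role, and the new endpoints are uniform. Thus \eqref{eq:sand} gives
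\begin{equation}\label{eq:infl}
 \sum_e\E\,d(X_t,X_t^e)\le Cn.
\end{equation}

\step{Step 2: Old seeds.}
Let $u$ be a uniform cell. Let $X^u$ be the chain after the seeds of $u$ in rounds up to $t-T$ are resampled. Apply \eqref{eq:sand} to $u$ and the cells adjacent to it in $G(A_n)$. This gives $\E\,d(X_s,X_s^u)\le C$ for every $s$.

After time $t-T$, the two chains use the same seeds. By \eqref{eq:coal}, the expected number of later rounds at which their distance lies in $[1,M]$ is at most a constant $C_M$. If they differ at time $t$, then they differ in each of the last $T$ rounds. Therefore
\begin{equation}\label{eq:oldseed}
 \Pp(X_t\ne X_t^u)\le\delta_T:=\inf_M\Bigl(\frac CM+\frac{C_M}T\Bigr),
 \qquad \delta_T\to0\ \text{ as }T\to\infty.
\end{equation}

\step{Step 3: Reduction to a subcritical graph.}
View $X=X_t$ as an array in $(\mathbb R^q)^n$, with $\|X\|^2=n^{-1}\sum_v\E|X_v|^2$. Fix $R$, and group the cells by the type of their $\chi$-labelled ball of radius $R+1$. Let $f_v$ be $X_v$ minus the empirical mean of $X$ over the group of $v$. Then $\|f\|^2=\langle f,X\rangle$.

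Reveal each edge with probability $\rho=1/(4\alpha)$. Let $g_v$ be the conditional mean of $f_v$ given the revealed edges, $\theta$, the freezing and all seeds. Take the Efron--Stein decomposition~\cite{ES} in the edges, conditionally on the other variables. Then $\|g\|^2=\sum_S\rho^{|S|}\|f_S\|^2$, while \eqref{eq:infl} gives $\sum_S|S|\|X_S\|^2\le C$. For every $k$, it follows that
\begin{equation}\label{eq:ES}
 \|f\|^2\le C\rho^{-k/2}\|g\|+Ck^{-1/2}.
\end{equation}

\step{Step 4: Symmetry.}
The revealed graph is subcritical. Call $v$ \emph{small} if its revealed component has at most $R$ edges. The \emph{class} of a small cell is the rooted $\chi$-labelled type of this component. There are finitely many classes.

Condition on everything except the choice of revealed edges. The probability that $v$ belongs to a given class depends only on its group. Hence the sum of $f$ over this class has conditional mean zero. Its variance is $o(n^2)$ on average, because the events for distant cells are independent. By conditioning, the sum of $g$ over each class is also $o(n)$ in $L^1$.

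Choose $v$ uniformly. If it is small, choose $v'$ uniformly from its class. The two cells lie in distinct components except with probability $o(1)$. The permutation exchanging these components preserves the revealed graph and $\chi$. So $g_v$ equals the value of $g_{v'}$ after the old seeds of the two components are exchanged.

Compare both arrangements of old seeds with a fresh sample, one cell at a time. By \eqref{eq:oldseed}, the exchange alters $X$, and hence $f$, with probability at most $4(R+1)\delta_T$. Therefore
\[
 \E|g_v-g_{v'}|^2\one_{\{v\text{ small}\}}\le CR\delta_T+o(1).
\]
Since the class means vanish,
\[
 \|g\|^2\le C\,\Pp(v\text{ is not small})+CR\delta_T+o(1).
\]
Choose $k$, then $R$, then $T$. By \eqref{eq:ES}, $\|f\|$ becomes arbitrarily small. Round the group means to signs and truncate at a large degree. This produces one of finitely many rules and proves the lemma.
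\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:reduce}, we may work in a cell model. Let $\gamma_-\ge0$ and $\gamma_+$ be the lower and upper limits of $n^{-1}\E\log\trel$. Suppose that $\gamma_-<\gamma_+$.

Adding a small constant to all fields preserves this inequality, and the limit $z$ is convex in that constant. We may therefore assume that $z$ is differentiable in it, with derivative $m^*$. Write $\mathsf M(\sigma)$ for the sum of the spins. By Chernoff's bound, for each $\eta>0$ there is $c_*>0$ such that, with high probability,
\begin{equation}\label{eq:mag}
 \mu\bigl(|\mathsf M-m^*n|\ge\eta n\bigr)\le e^{-2c_*n}.
\end{equation}
Put $s=(\gamma_-+\gamma_+)/2$. We choose $\eta$ small, then $p$, then $\varepsilon$. Below, $n$ runs along a sequence attaining $\gamma_+$, and $N$ along a sequence attaining $\gamma_-$.

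\step{Step 1: The chain is trapped at size $n$.}
Run the chain of Section~\ref{sec:local} for a uniform integer time $t\in[e^{sn},2e^{sn}]$. Let $X^+$ be the coupled copy with its unfrozen spins started at $+1$. With high probability at most $3pn$ cells are frozen, and then $\mu'\le e^{Cpn}\mu$.

Suppose that, given the graph, the freezing and $t$, the event $d(X_t,X_t^+)\le\eta n$ has probability at least $1/4$. By \eqref{eq:coal} and monotonicity, the relaxation time of this chain is at most $Cte^{C\eta n}$. Updates in an independent set are commuting projections, so the Dirichlet form of a round is at most the Glauber form $\Ee'$ of $\mu'$. The same bound thus holds for the Glauber dynamics of $\mu'$. Deleting the edges at frozen cells compares the latter with the dynamics of $\mu$, and gives
\[
 \trel\le e^{(s+C\eta+Cp+o(1))n}.
\]
For small $\eta$ and $p$, this fails with high probability.

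Hence $\mathsf M(X_t^+)-\mathsf M(X_t)>2\eta n$ with probability at least $3/4-o(1)$. Reversing all spins and fields if necessary, and passing to a subsequence, we may assume that
\[
 \Pp\bigl(\mathsf M(X_t)\le(m^*-\eta)n\bigr)\ge1/3.
\]
Let $g$ be the density of $X_t$ relative to $\mu'$, given the graph, the freezing and $t$. It is decreasing, since the initial density is decreasing and each update preserves this property, as in \cite{PW}. By \eqref{eq:mag}, if $Cp<c_*$, then $g(X_t)\ge e^{c_*n}$ with probability at least $1/3-o(1)$.

Each unfrozen spin is updated in a round with probability at least $2^{-\Delta-1}$. By convexity and the inequality $\operatorname{Ent}g\ge\operatorname{Var}\sqrt g$, a round lowers the relative entropy by at least $c\,\Ee'(\sqrt g)/n$. The initial relative entropy is $O(n)$. Averaging over $t$ shows that, with high probability,
\begin{equation}\label{eq:dir}
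 \Ee'(\sqrt g)\le n^3e^{-sn}.
\end{equation}
Given the graph and $t$, call a freezing pattern \emph{admissible} if it involves at most $3pn$ cells and satisfies \eqref{eq:dir}.

\step{Step 2: A local description of the trap.}
Apply Lemma~\ref{lem:local} with $\varepsilon/10$. There are finitely many rules, and $\log g\le Cn$. We can therefore fix $t$, $\theta$, a rule $\phi$ and a number $K_n\ge c_*$ such that the following event has probability at least $2n^{-2}$:
\begin{equation}\label{eq:event}
 \text{the pattern is admissible},\qquad d\bigl(X_t,\phi(A_n,\chi)\bigr)\le\varepsilon n,\qquad e^{K_nn}\le g(X_t)\le e^{K_nn+1}.
\end{equation}
Along a subsequence, the rule is fixed, $K_n\to K$, and the law of $\chi_v$ converges to a law $\nu$ with full support.

Let $\mathcal A_n$ be the set of graphs given which \eqref{eq:event} has probability at least $n^{-2}$. Then $\Pp(A_n\in\mathcal A_n)\ge n^{-2}$. For $A\in\mathcal A_n$, let $\mathcal W_A$ be the set of values of $\chi$ compatible with \eqref{eq:event}. It satisfies $\nu^{\otimes n}(\mathcal W_A)\ge e^{-o(n)}$. Given $A$ and \eqref{eq:event}, the pair $(\chi,X_t)$ meets the constraints of Corollary~\ref{cor:gibbs} within $o(1)$. Its cost is $K+Cp$, and its local constraint is $d(X_t,\phi)\le\varepsilon n$.

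\step{Step 3: Escaping at size $N$.}
By Corollary~\ref{cor:gibbs}, with high probability $A_N$ carries such a pair $(\chi,X)$ within $o(1)$. It also has $\tmix\le e^{(\gamma_-+o(1))N}$. Apply Lemma~\ref{lem:short} to the law of $X$, and couple the initial point of the path below $X$. The path has length at most $qN$. Choose nearly equally spaced points $\sigma^0,\dots,\sigma^k$ on it, including both ends, with $k=\lceil q/\varepsilon\rceil$. Up to errors $o(N)$:
\begin{enumerate}
\item[(i)] $\sigma^0$ exceeds $\phi(A_N,\chi)$ at no more than $\varepsilon N$ spins;
\item[(ii)] consecutive configurations are within distance $\varepsilon N$;
\item[(iii)] every $\sigma^i$ has cost $K+Cp+\gamma_-$, and $\sigma^k$ has cost zero.
\end{enumerate}
Conditions (i) and (ii) are local. Apply Corollary~\ref{cor:gibbs} again. Its failure probability is exponentially small, so some $A\in\mathcal A_n$ carries a labelling $(\chi,\sigma^0,\dots,\sigma^k)$ with these properties at size $n$, within $o(1)$.

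\step{Step 4: The contradiction.}
Fix this graph $A$. For an admissible pattern $\mathfrak z$, let $g_{\mathfrak z}$ be the corresponding density. Let $\sigma^{\mathfrak z}$ denote $\sigma$ overwritten by the frozen spins. Define the decreasing function
\[
 F(\sigma)=\max_{\mathfrak z\text{ admissible}}\min\Bigl\{1,\ e^{-K_nn/2}\sqrt{g_{\mathfrak z}(\sigma^{\mathfrak z})}\Bigr\}.
\]
There are at most $e^{\varpi(p)n}$ patterns. Overwriting changes weights and conductances by at most $e^{Cpn}$, and it is at most $e^{Cpn}$-to-one. By \eqref{eq:dir},
\begin{equation}\label{eq:F}
 \Ee(F)\le e^{(-K-s+\varpi(p))n},\qquad \mu(F^2)\le e^{(-K+\varpi(p))n}.
\end{equation}
Take $\varpi(p)<c_*$. Since $\sigma^k$ has cost zero, $F(\sigma^k)\to0$ in probability.

The law of $\chi$ is at most $e^{o(n)}\nu^{\otimes n}$, and $\nu^{\otimes n}(\mathcal W_A)\ge e^{-o(n)}$. By concentration for product measures, $\chi$ is within Hamming distance $o(n)$ of some $\chi'\in\mathcal W_A$ with high probability. Then $\phi(A,\chi)$ and $\phi(A,\chi')$ differ at $o(n)$ spins. By \eqref{eq:event}, there is a configuration $\sigma'$ within $\varepsilon n$ of $\phi(A,\chi')$ with $F(\sigma')=1$. Set $\sigma^{-1}=\sigma^0\wedge\sigma'$, and set $\sigma^{-1}=\sigma^0$ on the exceptional event. By (i), $d(\sigma^{-1},\sigma^0)\le3\varepsilon n$. By monotonicity, $F(\sigma^{-1})=1$ with high probability.

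Lemma~\ref{lem:poin}, (iii) and \eqref{eq:F} now give
\[
 1-o(1)\le\E\bigl(F(\sigma^{-1})-F(\sigma^k)\bigr)^2
 \le\exp\bigl\{\bigl(\gamma_--s+\varpi(p)+\varpi(\varepsilon)+o(1)\bigr)n\bigr\}.
\]
Here the functions $\varpi$ depend only on the cell model and $\beta$. Since $\gamma_-<s$, the right side tends to zero for small $p$ and $\varepsilon$. This contradiction shows that $\gamma_-=\gamma_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Work in a cell model, along a sequence attaining $\Phi_-=\liminf n^{-1}\E\Phi$. By Lemma~\ref{lem:mono}, there is an optimal path of length $qn$. Choose $k+1$ nearly equally spaced points on it. They realize a profile with zero entropies and the following local constraints: all energies are at most $\Phi_-n$, consecutive distances are at most $qn/k$, and the ends are $-\one$ and $\one$.

By Theorem~\ref{thm:transfer}, this profile is realized within $1/k$ with high probability at every large size. Join the resulting configurations to each other, and the ends to $-\one$ and $\one$, by geodesics. This gives $\Phi\le(\Phi_-+C/k)n$. Let $k\to\infty$ and apply Lemma~\ref{lem:reduce}.
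\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
Condition on the degrees and the fields. They satisfy \eqref{eq:ass} in probability, and $\sum_vd_v^2=O(n)$ with high probability. The graph is then a configuration model conditioned to be simple. This event has probability bounded away from zero~\cite{Jan}, so Theorems~\ref{thm:main} and~\ref{thm:barrier} apply.

In zero field, $\Hh(\sigma)-\Hh(-\one)$ equals $2\beta$ times the number of edges leaving the set of plus spins. Lemma~\ref{lem:mono} therefore gives $\Gamma^\star=2\beta\operatorname{cutwidth}(G_n)$.
\end{proof}

\end{document}
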